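# The approximation problem for Sobolev spaces on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1\le p<\infty$, the space $W^{k,p}(\Omega)$ has the approximation property for every open $\Omega\subset\mathbb R^n$ if and only if $p=2$, or $n=1$, or $(n,k)=(2,1)$. For $BV(\Omega)$ the condition is $n\le2$. In the positive cases the bounded approximation property holds. In dimensions $n\ge3$ the counterexamples are bounded domains homeomorphic to a ball. In particular, there are separable, even reflexive, Sobolev spaces on bounded Euclidean domains that have no Schauder basis.

## 1. Introduction

A Banach space has the *approximation property* (AP) if finite-rank operators approximate the identity uniformly on compact sets. It has the $\Lambda$-*bounded approximation property* ($\Lambda$-BAP) if these operators can be taken of norm at most $\Lambda$. A space with a Schauder basis has the BAP, and both properties pass to complemented subspaces. We use real scalars; the complex statements follow by complexification. Throughout, $1\le p<\infty$ and $1/p+1/q=1$.

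**Previous results.** If $\Omega$ admits a bounded linear extension operator, as the domains of Jones [Jo] do, then $W^{k,p}(\Omega)$ inherits the BAP from $W^{k,p}(\mathbb R^n)$. Bases on regular domains go back to [CD, FJN]; see the survey [PW]. Alberti, Csörnyei, Pełczyński and Preiss [ACPP] proved that $BV(\mathbb R^n)$ has the BAP. Roginskaya and Wojciechowski [RW] proved, with no assumption on the boundary, that $W^{1,1}(\Omega)$ has the BAP for every bounded simply connected planar domain.

The question behind these results is whether Sobolev spaces have the BAP on every domain. To my knowledge, [RW] is the strongest earlier result in this direction, and no domain was known on which the AP fails for some $p<\infty$. We answer the question for all $n$, $k$ and $p<\infty$.

**Theorem A.** *Let $n,k\ge1$ and $1\le p<\infty$. The following are equivalent.*

1. *$W^{k,p}(\Omega)$ has the BAP for every open $\Omega\subset\mathbb R^n$.*
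2. *$W^{k,p}(\Omega)$ has the AP for every bounded domain $\Omega\subset\mathbb R^n$.*
3. *$p=2$, or $n=1$, or $(n,k)=(2,1)$.*

*For $BV(\Omega)$, each of the statements 1 and 2 holds if and only if $n\le2$.*

This follows from two stronger theorems.

**Theorem B.** *There is an absolute constant $\Lambda$ such that, for every open $\Omega\subset\mathbb R^2$ and every $1\le p<\infty$, the spaces $W^{1,p}(\Omega)$ and $BV(\Omega)$ have the $\Lambda$-BAP.*

**Theorem C.** *Let $X$ be a closed subspace of $\ell_p$, assumed weak\*-closed if $p=1$.*

*(a) For $n\ge3$ and $k\ge1$ there is a bounded domain $\Omega\subset\mathbb R^n$, homeomorphic to an open ball, such that $X$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$. If $k=p=1$, this subspace is also complemented in $BV(\Omega)$.*

*(b) For $k\ge2$ there is a bounded domain $\Omega\subset\mathbb R^2$ such that $X$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$.*

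The domains in Theorem C depend on $X$, $k$ and $p$. Those in (b) are not simply connected.

**Method and credit.** Both theorems pass through weighted graphs. Theorem B splits a function into averages and local parts, as in [RW]. It then combines the Lipschitz extension theorem of Lee and Naor [LN] with a minimax argument of the kind used for vertex sparsifiers and oblivious routing [MM, E+, ER]. For Theorem C we first place $X$ in a graph space by averaging derivatives, an idea from Godefroy and Kalton [GK]. We then realize every weighted graph by a domain. The three-dimensional construction is in the spirit of the realization of nonlocal energies in homogenization [CS]. The planar construction uses a higher-degree form of Maxwell's correspondence between stresses and piecewise affine functions.

**Graph spaces.** A *weighted graph* $G$ is a finite or countable connected graph $(V,E)$ with a root $0\in V$, oriented edges, and weights $a_e>0$. Parallel edges and infinite degrees are allowed, but loops are not. Put
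$$\delta f(e)=a_e\big(f(e^+)-f(e^-)\big),\qquad \mathcal D_p(G)=\{f:V\to\mathbb R:\ f(0)=0,\ \|f\|:=\|\delta f\|_{\ell_p(E)}<\infty\}.$$
This is a Banach space on which point evaluations are continuous.

To show that $Z$ is isomorphic to a complemented subspace of $W$, we always construct bounded operators $A:Z\to W$ and $B:W\to Z$ with $BA=I$.

## 2. First-order spaces in the plane

We use the following result.

**Theorem (Lee–Naor [LN]).** *For each $h$ there is $\Lambda_h<\infty$ with the following property. Give the vertex set $V$ of a finite connected graph with no $K_h$ minor the shortest-path metric defined by arbitrary positive edge lengths. Then every $1$-Lipschitz map from a subset of $V$ to a Banach space has a $\Lambda_h$-Lipschitz extension to $V$.*

**Proposition 2.1.** *If $G$ has no $K_h$ minor, then $\mathcal D_p(G)$ has the $(1+3\Lambda_h)$-BAP.*

*Proof.* Write $\Lambda=\Lambda_h$. Fix $f_1,\dots,f_m\in\mathcal D_p(G)$ and $\varepsilon>0$, and put $g=\varepsilon^{-1}\sum_i|\delta f_i|$. Choose a finite set $F\subset E$ with $\|1_{E\setminus F}\,g\|_p\le1$. Let $S$ consist of the root and the endpoints of the edges in $F$.

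Call a linear operator $T$ an *extension* if $Tf$ depends only on $f|_S$ and agrees with $f$ on $S$. We shall find an extension such that
$$\|1_{E\setminus F}\,\delta Tf\|_p\le3\Lambda\quad\text{whenever }\|f\|\le1\text{ or }|\delta f|\le g.\tag{2.1}$$
This suffices. Such a $T$ has finite rank and $\delta Tf=\delta f$ on $F$. Hence $\|T\|\le1+3\Lambda$ and $\|Tf_i-f_i\|\le(1+3\Lambda)\varepsilon$.

*Finite graphs.* Let $\mathcal M$ be the set of nonnegative $E\times E$ matrices $M$ for which some extension $T$ satisfies $|\delta Tf|\le M|\delta f|$ coordinatewise for all $f$. This set is convex. We claim:
$$\text{for each }w\in(0,\infty)^E\text{ there is }M\in\mathcal M\text{ with }Mw\le\Lambda w.\tag{2.2}$$

Give $e$ the length $w_e/a_e$. Let $Y$ be the dual of the space of Lipschitz functions on $S$ that vanish at the root. Evaluation is a $1$-Lipschitz map $S\to Y$. Extend it to a $\Lambda$-Lipschitz map $\Psi:V\to Y$, and put $Tf(v)=\langle\Psi(v),f|_S\rangle$. Then
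$$|\delta Tf(e)|\le\Lambda w_e\max_{e'}\frac{|\delta f(e')|}{w_{e'}}.$$
By Hahn–Banach, $\delta Tf(e)=\sum_{e'}\mu_{ee'}\delta f(e')$ with $\sum_{e'}|\mu_{ee'}|w_{e'}\le\Lambda w_e$. The matrix $(|\mu_{ee'}|)$ proves (2.2).

For probability vectors $\alpha,\beta$ on $E$, set
$$\Phi(M;\alpha,\beta)=\sum_{e\notin F}\sum_{e'}M_{ee'}\,\alpha_e^{1/q}\big(\beta_{e'}^{1/p}+g_{e'}\big),$$
where $\alpha_e^{1/q}$ means $1$ if $p=1$. This continuous function is affine in $M$. It is jointly concave in $(\alpha,\beta)$, because $1/p+1/q=1$.

Apply (2.2) to $w=\beta^{1/p}+g+s$ and let $s\downarrow0$. Hölder's inequality gives $\inf_M\Phi(M;\alpha,\beta)\le2\Lambda$. The pairs $(\alpha,\beta)$ form a compact convex set. The minimax theorem [Si] therefore gives a single $M\in\mathcal M$ with $\Phi(M;\alpha,\beta)\le3\Lambda$ for all $\alpha,\beta$. Maximizing over $\alpha$, we obtain
$$\|1_{E\setminus F}\,M(\beta^{1/p}+g)\|_p\le3\Lambda\quad\text{for every }\beta.$$
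The extension belonging to $M$ satisfies (2.1).

*Infinite graphs.* Exhaust $G$ by finite connected subgraphs $G_N$ containing $S$ and $F$. Let $T_N$ be the extensions just constructed. The norm of $T_Nf$ in $\mathcal D_p(G_N)$ is at most $(1+3\Lambda)\|f\|$, so $T_Nf(v)$ is bounded in $N$ for each $v$. Define $Tf(v)$ as its limit along a fixed free ultrafilter. Then $T$ is an extension, and (2.1) passes to the limit on every finite set of edges. ∎

*Remark.* Taking $F=\varnothing$, $g=0$ and any $S$ containing the root, the same proof gives linear extension operators on finite $K_h$-minor-free graphs, with a bound independent of $p$ and of the weights. For extension from the leaves of a tree, a bound depending on $p\in(1,\infty)$ was proved in [YYZ], following [FK].

**Proof of Theorem B.** Let $\mathcal W$ be the family of maximal closed dyadic squares $Q$ with side $s_Q\le1$ and $5Q\subset\Omega$. These tile $\Omega$, and the sides of touching squares differ by a factor of at most $2$. The open squares $Q^*=\operatorname{int}\frac98Q$ have bounded overlap, and two of them meet only if the original squares touch. Choose a partition of unity $\varphi_Q\in C_c^\infty(Q^*)$ with $|\nabla\varphi_Q|\le C/s_Q$.

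Define $G$ on $\mathcal W\cup\{0\}$ as follows. Join two squares that share a segment by an edge of weight $\min(s_Q,s_{Q'})^{2/p-1}$. Join each $Q$ to the root by an edge of weight $s_Q^{2/p}$. Deleting the root leaves a planar graph, so $G$ has no $K_6$ minor. In this planar graph, touching squares are at distance at most $2$.

Let $Y_Q$ be $W^{1,p}(Q^*)$ with the norm $s_Q^{-1}\|g\|_p+\|\nabla g\|_p$. By scaling and reflection, these spaces are uniformly isomorphic to uniformly complemented subspaces of $W^{1,p}(\mathbb T^2)$, where Fejér means give the $1$-BAP. By Proposition 2.1, the space
$$Z=\mathcal D_p(G)\oplus\Big(\sum_QY_Q\Big)_{\ell_p}$$
has the BAP with an absolute constant.

Write $u_Q$ for the mean of $u$ on $Q$, and define
$$Au=\big((u_Q)_Q,\ (u|_{Q^*}-u_Q)_Q\big),\qquad B\big(f,(g_Q)\big)=\sum_Q\varphi_Q\,\big(f(Q)+g_Q\big).$$
The Poincaré inequality gives $\|u-u_Q\|_{Y_Q}\le C\|\nabla u\|_{L_p(Q^*)}$. For touching squares it gives
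$$s_Q^{2/p-1}|u_Q-u_{Q'}|\le C\|\nabla u\|_{L_p(Q^*\cup Q'^*)}.$$
Also $s_Q^{2/p}|u_Q|\le\|u\|_{L_p(Q)}$. Thus $A:W^{1,p}(\Omega)\to Z$ is bounded.

On $Q$ we have $\nabla\sum_{Q'}f(Q')\varphi_{Q'}=\sum_{Q'}(f(Q')-f(Q))\nabla\varphi_{Q'}$. Together with bounded overlap and $s_Q\le1$, this shows that $B$ is bounded. All constants are absolute, and $BA=I$.

For $BV$, take $p=1$ and $Y_Q=BV(Q^*)$, and use total variations in place of the integrals of $|\nabla u|$. The space $BV$ of a square is complemented in $BV(\mathbb R^2)$, so it has the BAP by [ACPP]. ∎

## 3. Subspaces of $\ell_p$ are complemented in graph spaces

**Proposition 3.1.** *Let $X\ne\{0\}$ be as in Theorem C. There is an infinite weighted graph $G$ such that $X$ is isomorphic to a complemented subspace of $\mathcal D_p(G)$.*

*Proof. Step 1: finitely supported equations.* Write $X=H^\perp$, where $H$ is a closed subspace of $\ell_q$, or of $c_0$ if $p=1$. Choose a biorthogonal system $(h_i,h_i^*)$ whose vectors have dense span in $H$, and extend the $h_i^*$ to the ambient space. Choose finitely supported $h_i'$ with $\sum\|h_i^*\|\|h_i'-h_i\|<1$.

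The automorphism $I+\sum h_i^*\otimes(h_i'-h_i)$ sends $h_i$ to $h_i'$. Its adjoint maps $\{h_i'\}^\perp$ onto $X$. We may therefore assume that $X$ is defined in $\ell_p$ by finitely supported linear equations.

*Step 2: averaged derivatives.* Let $z_j\in X^*$ be the $j$th coordinate functional, and let $Y$ be the closed span of the $z_j$. Take independent random variables $\tau_j$ with density $g(s)=1/(\pi\cosh s)$, and put
$$\xi=\sum_{j\ge1}2^{-j}\tau_jz_j\in Y.$$
Then $\mathbb E\|\xi\|^p<\infty$. For Borel $F$ with $\mathbb E|F(\xi)|<\infty$, define
$$b_j(F)=2^j\,\mathbb E\big[F(\xi)\tanh\tau_j\big].$$

For finitely supported $c$, a change of variables gives
$$\mathbb EF\Big(\xi+\sum c_jz_j\Big)=\mathbb E\Big[F(\xi)\prod_j\frac{g(\tau_j-2^jc_j)}{g(\tau_j)}\Big].\tag{3.1}$$
We have $-g'/g=\tanh$ and $|g'|,|g''|\le g$. Hence $|g(s-h)/g(s)-1-h\tanh s|\le2h^2$ for $|h|\le1$. It follows that
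$$\Big|8^j\,\mathbb E\big[F(\xi+8^{-j}z_j)-F(\xi)\big]-b_j(F)\Big|\le2^{1-j}\,\mathbb E|F(\xi)|.\tag{3.2}$$
Replacing $c$ by $sc$ in (3.1) and differentiating at $s=0$ also gives
$$\sum c_jz_j=0\quad\Longrightarrow\quad\sum c_jb_j(F)=0.\tag{3.3}$$

*Step 3: the graph.* Put $\pi_0=0$. For $m\ge1$ choose a Borel map $\pi_m:Y\to Y$ with countable range and $\|\pi_my-y\|\le16^{-m}$. Let $V$ be the set of values taken with positive probability by some $\pi_m\xi$. It is infinite because $\xi$ is unbounded. For $f:V\to\mathbb R$ with $f(0)=0$, put $F_m=f\circ\pi_m$ and
$$\|f\|^p=\sum_{m\ge0}4^{mp}\,\mathbb E|F_{m+1}(\xi)-F_m(\xi)|^p+\sum_{j\ge1}8^{jp}\,\mathbb E|F_j(\xi+8^{-j}z_j)-F_j(\xi)|^p.\tag{3.4}$$
All terms are defined almost surely, by (3.1). Expanding the expectations exhibits (3.4) as the norm of $\mathcal D_p(G)$ for a weighted graph on $V$. The edges from the first sum connect every vertex to $0$.

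Put $Ax(v)=\langle v,x\rangle$. For $f=Ax$, the first sum in (3.4) is at most $C\|x\|^p$. The $j$th term of the second is at most $(|x_j|+2^{1-j}\|x\|)^p$. Thus $A:X\to\mathcal D_p(G)$ is bounded.

For any $f\in\mathcal D_p(G)$, the first sum shows that $F_m$ converges in $L_1$ of the law of $\xi$ to some $F$, with
$$\mathbb E|F(\xi)-F_m(\xi)|\le2\cdot4^{-m}\|f\|,\qquad\mathbb E|F_m(\xi)|\le2\|f\|.$$
Define $Bf=(b_j(F))_j$. We have $|b_j(F-F_j)|\le2^{1-j}\|f\|$. Applying (3.2) to $F_j$ gives
$$|b_j(F)|\le8^j\,\mathbb E|F_j(\xi+8^{-j}z_j)-F_j(\xi)|+6\cdot2^{-j}\|f\|.$$
Hence $B$ is bounded into $\ell_p$. By (3.3), $Bf$ satisfies the equations defining $X$, so $Bf\in X$.

Finally, if $f=Ax$ then $F(y)=\langle y,x\rangle$. Independence and integration by parts give $b_j(F)=x_j\,\mathbb E[\tau_j\tanh\tau_j]=x_j$. Thus $BA=I$. ∎

For $p\ne2$, the space $\ell_p$ has a closed subspace without the AP. This is due to Enflo and Davie for $p>2$ [En, Da], and to Szankowski for $p<2$ [Sz]. For $p=1$ we need a weak\*-closed example. Szankowski's method provides one, and we include the verification.

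**Lemma 3.2.** *Some weak\*-closed subspace of $\ell_1$ fails the AP.*

*Proof.* Consider binary words $w$ of length $|w|\ge3$. The *type* of $w$ consists of $|w|\bmod3$ and its last two letters. Label the twelve types by the residues modulo $12$, and put
$$I(w)=\{1\le i\le|w|-3:\ i\equiv\operatorname{type}(w)\pmod{12}\}.$$
Call two words equivalent if they have the same length and type and agree at the positions in $I(w)$. Let $E$ be the $\ell_1$-sum, over the equivalence classes, of the Euclidean spaces on those classes.

Let $X\subset E$ be defined by the equations
$$z_s^*(x):=\tfrac12(x_{s0}-x_{s1})=\tfrac14\sum_{a,b\in\{0,1\}}x_{sab}\qquad(|s|\ge2).$$
Each Euclidean block embeds into some $\ell_1^N$ with distortion at most $2$. The resulting copy of $X$ in $\ell_1$ is defined by finitely supported equations, so it is weak\*-closed.

The vectors $z_s=e_{s0}-e_{s1}+\sum_{a,b}e_{sab}$ lie in $X$ and satisfy $z_s^*(z_s)=1$. For an operator $T$ on $X$, put
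$$\beta_n(T)=2^{-n}\sum_{|s|=n}z_s^*(Tz_s).$$
Then $\beta_n(I)=1$. For finite-rank $T$ we have $\beta_n(T)\to0$, since $\|z_s\|\le6$ and $z_s^*(x)\to0$ for each $x$.

For $n\ge3$, use the first expression for $z_s^*$ in $\beta_n$ and the second in $\beta_{n-1}$. This gives
$$\beta_n(T)-\beta_{n-1}(T)=2^{-n-1}\sum_{|w|=n+1}(Ty_w)_w,\qquad y_{sab}=(-1)^bz_{sa}-z_s.$$
The coordinate $sab$ of $y_{sab}$ vanishes. Hence $y_{sab}=\sum_\omega c_\omega e_{s\omega}$, where $1\le|\omega|\le3$ and $\omega\ne ab$. The coefficients depend only on $a,b$, and $\sum|c_\omega|\le12$.

Partition the words of length $n+1$ into *batches*, the batch of $w$ being the set of words that agree with $w$ outside $I(w)$. A batch $J$ has at least $c2^{n/12}$ elements. They are pairwise inequivalent, so $\|\sum_{w\in J}\pm e_w^*\|\le1$.

Fix $\omega$ as above. The words $s\omega$ with $sab\in J$ have a common type, different from the type of $J$. They differ only at positions in $I(w)$, so they are all equivalent. Therefore $\|\sum_{w\in J}\pm y_w\|\le12|J|^{1/2}$.

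Let $V_n$ be the finite set of all vectors $|J|^{-1}\sum_{w\in J}\pm y_w$. Their norms are at most $C2^{-n/24}$. With independent random signs $\epsilon_w$,
$$\sum_{w\in J}(Ty_w)_w=\mathbb E\Big\langle\sum_{w\in J}\epsilon_we_w^*,\ T\sum_{w\in J}\epsilon_wy_w\Big\rangle.$$
Thus $|\beta_n(T)-\beta_{n-1}(T)|\le\max_{v\in V_n}\|Tv\|$.

It follows that $\beta=\lim\beta_n$ exists and that $|\beta(T)|\le C\sup_{x\in K}\|Tx\|$ for the compact set $K=\{0\}\cup\{z_s:|s|=2\}\cup\bigcup_nn^2V_n$. Since $\beta(I-T)=1$ for every finite-rank $T$, the space $X$ fails the AP. ∎

## 4. Two tools for realizing a graph by a domain

Fix $k$ and $p$, and put $d=k-1$. From now on $C$ denotes constants depending only on $k$ and $p$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,-\frac14]$ and $\chi=1$ on $[\frac14,\infty)$.

### Narrow channels

For an open cube $D$, let $\Pi_Du$ be the polynomial of degree at most $d$ with the same moments of order at most $d$ on $D$ as $u$. This projection commutes with similarities. If $D$ has side $r$, the Poincaré inequality gives $\|u-\Pi_Du\|_{L_p(D)}\le Cr^k\|\nabla^ku\|_{L_p(D)}$.

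If $D,D'$ lie in a connected open set $Y$, a finite chain of overlapping cubes gives
$$\|\Pi_Du-\Pi_{D'}u\|\le K(Y,D,D')\,\|\nabla^ku\|_{L_p(Y)},\tag{4.1}$$
for any fixed norm on the polynomials.

For $0<\rho\le L\le R/2\le1/2$, define the *dumbbell*
$$\mathcal N(R,L,\rho)=\{x\in(-R,R)^n:\ |x_n|>L\ \text{ or }\ \max_{i<n}|x_i|<\rho\}.$$
Its two *blocks* are the parts where $\pm x_n>L$, and the rest is its *channel*. Let $D_\pm$ be the cubes of side $R/2$ centred at $\pm\frac34Re_n$. Put
$$\Delta=\Pi_{D_+}u-\Pi_{D_-}u,\qquad\mathcal E=\|\nabla^ku\|_{L_p(\mathcal N)}.$$

**Lemma 4.1.** *(a) If $n=3$, $R=1$ and $L=1/2$, then $|\partial^\alpha\Delta(0)|\le C\rho^{-2/p}\mathcal E$ for all $|\alpha|\le d$.*

*(b) If $n=2$, $L=\eta$ and $\rho=\eta^{2p-1}$, then*
$$|\partial^\alpha\Delta(0)|\le C\eta^{-1}\mathcal E\quad(|\alpha|=d),\qquad|\partial^\alpha\Delta(0)|\le C\mathcal E\quad(|\alpha|<d).$$

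*Proof.* For $|s|\le3R/4$, the cube centred at $se_n$ with side $\frac14(\rho+(|s|-L)_+)$ lies in $\mathcal N$. Moving along the axis in steps of a quarter of this side gives a chain of cubes $D_i$, of sides $r_i$, from $D_-$ to $D_+$.

The chain has bounded overlap, and consecutive cubes intersect in a set containing a cube of comparable size. It has $O(L/\rho)$ cubes of size comparable to $\rho$, and $O(1)$ cubes of each larger dyadic size. The cube $D_i$ lies within distance $C(L+r_i)$ of the origin.

Let $\Delta_i=\Pi_{D_{i+1}}u-\Pi_{D_i}u$ and $\mathcal E_i=\|\nabla^ku\|_{L_p(D_i\cup D_{i+1})}$. The Poincaré inequality gives $|\partial^\beta\Delta_i|\le Cr_i^{k-|\beta|-n/p}\mathcal E_i$ on $D_i$. Taylor's formula and Hölder's inequality yield
$$|\partial^\alpha\Delta(0)|\le C\,\big\|\big((L+r_i)^{d-|\alpha|}\,r_i^{1-n/p}\big)_i\big\|_{\ell_q}\,\mathcal E.$$

In (a), the smallest cubes contribute at most $C\rho^{1-3/p}\rho^{-1/q}=C\rho^{-2/p}$. The others contribute at most $C\sum r_i^{-2/p}\le C\rho^{-2/p}$.

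In (b), we have $\|(r_i^{1-2/p})\|_q\le C/\eta$. Indeed, the smallest cubes contribute at most $C\rho^{1-2/p}(\eta/\rho)^{1/q}=C/\eta$. For the others, use $1-2/p\ge-1/(2p-1)$ and sum a geometric series. This proves the case $|\alpha|=d$.

If $|\alpha|<d$, the norm is at most
$$C\eta\,\|(r_i^{1-2/p})\|_q+C\|(r_i^{2/q})\|_q\le C,$$
because $\sum r_i^2\le C$. When $q=\infty$, the last sequence is identically $1$. ∎

For $k=p=1$, (4.1) and Lemma 4.1 hold for $BV$ functions, with total variations and the same proofs.

### A criterion for complementation

Fix an infinite weighted graph $G$. Number its vertices $0,1,2,\dots$ and its edges $1,2,\dots$. Write the elements of $Z=\mathcal D_p(G)$ as $t=(t_v)$, with $t_0=0$. Then
$$\|t\|^p=\sum_j|\lambda_j(t)|^p,\qquad\lambda_j(t)=a_j(t_{v_j}-t_{v_j'}).$$
Choose $0=N_0<N_1<\cdots$ with $v_j,v_j'\le N_j$.

Each domain will be assembled from scaled copies of finite *patterns*, arranged in generations. A *schedule* is a sequence of integers $1\le m_1<m_2<\cdots$. Generation $m$ belongs to *stage* $j$ if $m_j\le m<m_{j+1}$.

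All patterns are chosen before the schedule. The symbol $K_j$ denotes constants that may depend on $j,k,p,G$ and the patterns, but not on the schedule. Only finitely many occur for each $j$, and we take their maximum. Given $\gamma>1$, we may therefore choose the schedule so that
$$K_j\gamma^{-m_j}(1+a_1+\dots+a_j)\le2^{-j}.\tag{4.2}$$

**Lemma 4.2.** *Assume (4.2), and let $A:Z\to W^{k,p}(\Omega)$ be bounded. Suppose there are disjoint sets $\Omega_j\subset\Omega$ and, for each generation $m$ of each stage $j$, a linear map $B^m:W^{k,p}(\Omega)\to\mathbb R^{N_j}$, such that:*

- *(R1) $B^mAt=(t_1,\dots,t_{N_j})$;*
- *(R2) $|B_i^{m+1}u-B_i^mu|\le K_j\gamma^{-m}\|u\|$ for $i\le N_j$;*
- *(R3) $|\lambda_j(B^{m_j}u)|\le C\|\nabla^ku\|_{L_p(\Omega_j)}+K_j\gamma^{-m_j}\|u\|$.*

*Then $A$ has a bounded left inverse. For $k=p=1$, the same holds with $BV(\Omega)$ and total variations.*

*Proof.* By (R2) and (4.2), the limits $(Bu)_i=\lim_mB_i^mu$ exist, and
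$$|\lambda_j(Bu)-\lambda_j(B^{m_j}u)|\le\frac{2a_j}{1-\gamma^{-1}}\sum_{l\ge j}K_l\gamma^{-m_l}\|u\|\le\frac{4\cdot2^{-j}}{1-\gamma^{-1}}\|u\|.$$
By (R3) and the disjointness of the $\Omega_j$, the map $B$ is bounded into $Z$. By (R1), $BA=I$. ∎

## 5. Every graph is realized by a topological ball in $\mathbb R^3$

**Proposition 5.1.** *For every $k\ge1$ there is a bounded domain $\Omega\subset\mathbb R^3$, homeomorphic to an open ball, such that $Z$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$. If $k=p=1$, this subspace is also complemented in $BV(\Omega)$.*

Each vertex will be represented by a branching system of tubes, and each edge by many narrow channels in parallel. Repeated branching makes the errors caused by the tubes arbitrarily small, however complicated the tubes are.

*Proof. Step 1: the frame.* Let $Q=[0,1]^3$. Choose homotheties $\phi_1,\dots,\phi_8$ of ratio $r=2/5$ that map $Q$ to disjoint cubes in its interior. For a word $w=i_1\dots i_m$, put $\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_m}$. Let $\mathcal K$ be the associated Cantor set, and $\sigma$ the probability measure on it with $\sigma=\frac18\sum_i(\phi_i)_*\sigma$. Put
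$$\gamma=(8r^3)^{1/p}r^{-k}.$$
Then $\gamma^p\ge8r^2>1$, while $8r^3<1$.

Let $\mathcal C=\operatorname{int}Q\setminus\bigcup_i\phi_iQ$. The *cells* $\phi_w\mathcal C$ are disjoint, are locally finite in $\mathbb R^3\setminus\mathcal K$, and cover $Q$ up to a null set.

Thicken a polygonal tree in $\overline{\mathcal C}$ that joins the centre of the bottom face of $Q$ to its eight images. This gives a closed polyhedral ball $T\subset\overline{\mathcal C}$, with $\mathcal C\setminus T\ne\varnothing$, which meets $\partial\mathcal C$ exactly in a small square $\Sigma$ of the bottom face and in the squares $\phi_i\Sigma$.

Each set $\bigcup_{|w|\le m}\phi_wT$ is a polyhedral ball, since it is obtained by successively attaching balls along discs. Let $U$ be the increasing union of their interiors. An increasing union of open $3$-cells is an open $3$-cell [Br], so $U$ is homeomorphic to an open ball.

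*Step 2: the patterns.* Fix a closed cube $H\subset\operatorname{int}T$, and identify it by a homothety with $[-1,1]^3$. Let $H_\pm$ be the blocks of $\mathcal N(1,\frac12,\rho)$ in these coordinates. They do not depend on $\rho$.

Fix open cubes $D_0,D_1,\dots$ centred in $\Sigma$, called *ports*. Take them so small that $\phi_i\overline{D_v}\subset\operatorname{int}(T\cup\phi_iT)$, and that the sets $H$, $\overline{D_v}$, $\phi_i\overline{D_v}$ are pairwise disjoint.

For each $j$ and $0\le v\le N_j$, form a connected open polyhedral set $Y_{j,v}$ by joining $D_v$ to each of the eight cubes $\phi_iD_v$ with thin tubes. For $v=v_j$, also attach $H_+$ by a tube through its top face. For $v=v_j'$, attach $H_-$ through its bottom face.

The tubes follow polygonal arcs and have closures in $\operatorname{int}T$. Except for the stated attachments, their closures avoid $H$ and all $\overline{D_{v'}}$, $\phi_i\overline{D_{v'}}$ with $v'\le N_{j+1}$. Polygonal arcs do not separate a three-dimensional domain. We can therefore choose the arcs disjoint, and the tubes so thin, that the $Y_{j,v}$ have disjoint closures for fixed $j$ and that removing $H$, these closed ports and the closed tubes leaves $\mathcal C$ connected.

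Now choose a schedule satisfying (4.2) and
$$\sum_jK_j^p(8r^3)^{m_j}<\infty,\qquad\rho_j:=(a_j\gamma^{-m_j})^{p/2}\le\tfrac12.$$
Let $\Omega_*\subset U$ be the union of the following open sets:

- the sets $\phi_wY_{j,v}$, where $|w|$ is a generation of stage $j$ and $v\le N_j$;
- the dumbbells $\phi_w\mathcal N_j$, where $|w|=m_j$ and $\mathcal N_j=\mathcal N(1,\frac12,\rho_j)\subset H$.

*Step 3: the embedding.* Put $At=t_v$ on every $\phi_wY_{j,v}$. On a dumbbell of stage $j$, in its own coordinates, put
$$At=t_{v_j'}+\chi(x_3)(t_{v_j}-t_{v_j'}).$$
These definitions agree on overlaps.

On generation $m$ of stage $j$ we have $|At|\le K_j\|t\|$, and this generation has volume at most $C(8r^3)^m$. So $A$ is bounded into $L_p(\Omega_*)$.

Derivatives of orders $1,\dots,k$ vanish outside the channels. The channels of stage $j$ have total volume at most $C(8r^3)^{m_j}\rho_j^2$. The integral over them of the $p$th powers of these derivatives is therefore at most
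$$C(8r^3)^{m_j}\rho_j^2\,r^{-kpm_j}|t_{v_j}-t_{v_j'}|^p=C|\lambda_j(t)|^p.$$
Thus $A:Z\to W^{k,p}(\Omega_*)$ is bounded.

*Step 4: enlarging $\Omega_*$ to a ball.* Near each point of $\overline{\Omega_*}\setminus\mathcal K$, the formula for $At$ extends smoothly and involves at most two coordinates of $t$. A fixed locally finite partition of unity extends $At$, linearly in $t$, to a smooth function on $\mathbb R^3\setminus\mathcal K$. On each cell, the derivatives of this function of order at most $k$ are bounded by $M_w\|t\|$, for some constant $M_w$. Choose $\varepsilon_w>0$ with $\sum_wM_w^p\varepsilon_w<\infty$.

By Step 2, the open set $O_w=\phi_w\mathcal C\setminus\overline{\Omega_*}$ is connected. It contains the nonempty open set $\phi_w(\mathcal C\setminus T)$, which misses $U$. By Vitali's theorem, finitely many disjoint closed balls in $O_w$ cover $O_w$ up to measure $\varepsilon_w$.

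There is a compactly supported diffeomorphism $h_w$ of $O_w$ whose inverse carries these balls into $\phi_w(\mathcal C\setminus T)$. To obtain the inverse, shrink the balls radially and then move their centres inside the connected set $O_w$. It follows that $h_w(U\cap O_w)$ has measure at most $\varepsilon_w$.

By local finiteness, the $h_w$ combine to a diffeomorphism $h$ of $\mathbb R^3\setminus\mathcal K$, equal to the identity outside the sets $O_w$. Put $\Omega=h(U)$. This is a topological ball in $Q$ containing $\Omega_*$. Up to a null set, $\Omega\setminus\Omega_*$ is the union of the sets $h_w(U\cap O_w)$. Hence $A:Z\to W^{k,p}(\Omega)$ is bounded.

*Step 5: the left inverse.* Write $u_w=u\circ\phi_w$. For a generation $m$ of stage $j$ and $v\le N_j$, define
$$b_v^m(u)=8^{-m}\sum_{|w|=m}\int\Pi_{D_v}u_w\,d\sigma,\qquad B_v^mu=b_v^m(u)-b_0^m(u).$$
Condition (R1) is immediate.

If the sets $\phi_wY$ with $|w|=m$ are disjoint subsets of $\Omega$, scaling and Hölder's inequality give
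$$8^{-m}\sum_{|w|=m}\|\nabla^ku_w\|_{L_p(Y)}\le\gamma^{-m}\|\nabla^ku\|_{L_p(\bigcup_w\phi_wY)}.\tag{5.1}$$
The self-similarity of $\sigma$ gives
$$b_v^{m+1}(u)-b_v^m(u)=8^{-m-1}\sum_{|w|=m}\sum_{i=1}^8\int\big(\Pi_{\phi_iD_v}u_w-\Pi_{D_v}u_w\big)\circ\phi_i\,d\sigma.$$
Applying (4.1) and (5.1) with $Y=Y_{j,v}$ proves (R2).

Finally, let $|w|=m_j$. Use (4.1) in $Y_{j,v_j}$ and $Y_{j,v_j'}$, and Lemma 4.1(a) in the dumbbell between them. This gives
$$\sup_Q\big|\Pi_{D_{v_j}}u_w-\Pi_{D_{v_j'}}u_w\big|\le C\rho_j^{-2/p}\|\nabla^ku_w\|_{L_p(\mathcal N_j)}+K_j\|\nabla^ku_w\|_{L_p(Y_{j,v_j}\cup Y_{j,v_j'})}.$$
Multiply by $a_j$ and average over $w$. Since $a_j\rho_j^{-2/p}\gamma^{-m_j}=1$, inequality (5.1) yields (R3) with $\Omega_j=\bigcup_{|w|=m_j}\phi_w\mathcal N_j$.

Lemma 4.2 now applies. For $k=p=1$, every estimate in this step also holds for $u\in BV(\Omega)$. ∎

## 6. Every graph is realized in the plane when $k\ge2$

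Now $d\ge1$. Tubes carrying different constants cannot cross in the plane. We instead encode a number $c$ as a *crease*: a jump $c\,\ell^d$ of a piecewise polynomial across a line $\{\ell=0\}$. Creases can cross without interacting.

### Stresses

For an oriented segment $e$, let $\ell_e$ be the signed distance to its line, positive on the left. Consider a finite plane graph in $[0,1]^2$ with straight oriented edges. A *stress* on it is a family of numbers $(c_e)$ such that, at every vertex in the open square,
$$\sum_{e\text{ incoming}}c_e\ell_e^d=\sum_{e\text{ outgoing}}c_e\ell_e^d.\tag{6.1}$$
Put $y_i=1/(i+1)$ and $\theta=4^{2/p}/2$.

**Lemma 6.1.** *Let $0\le N'\le N$, and let $\lambda$ be a nonzero linear form on $\mathbb R^N$. There is a plane graph as above with the following properties.*

1. *It meets the boundary of the square only at vertices of degree one. These are the endpoints $(0,y_i)$, $1\le i\le N'$, of horizontal input edges, the endpoints $(1,y_i/4)$, $1\le i\le N$, of horizontal output edges, and some interior points of the top side. Inputs and outputs are oriented to the right.*
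2. *Its stresses are parametrized by a linear bijection $t\mapsto(c_e(t))$, $t\in\mathbb R^N$. The coefficient is $t_i$ on the $i$th input, $\theta t_i$ on the $i$th output, and $\lambda(t)$ on one distinguished edge, called the gauge.*

*Proof.* By the Vandermonde determinant, the $d$th powers of any $d+1$ pairwise nonproportional linear forms on $\mathbb R^2$ are a basis of the homogeneous polynomials of degree $d$. This has three consequences.

*Crossings.* At a transversal crossing of two segments, (6.1) says exactly that each segment keeps its coefficient. This uses $d\ge1$.

*Rigid vertices.* Call a vertex rigid if it has $d+2$ pairwise nonparallel edges. There the solutions of (6.1) form a line, and a nonzero solution has no zero coefficient. Thus any one coefficient may be prescribed, and it determines the others.

*Adjustable ratios.* Suppose two edges $e,e'$ of a rigid vertex are given. The directions $\nu_1,\dots,\nu_d$ of the others can be chosen to make $c_{e'}/c_e$ any prescribed nonzero number. Indeed, applying $\partial_{\nu_1}\cdots\partial_{\nu_d}$ to (6.1) gives
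$$\frac{c_{e'}}{c_e}=\pm\prod_{i=1}^d\frac{\partial_{\nu_i}\ell_e}{\partial_{\nu_i}\ell_{e'}},$$
with a sign that depends only on the orientations of $e$ and $e'$. The quotient $\partial_\nu\ell_e/\partial_\nu\ell_{e'}$ maps the directions not parallel to $e$ or $e'$ bijectively onto $\mathbb R\setminus\{0\}$. Every nonzero number is a product of $d$ distinct nonzero numbers.

Now draw the inputs, the outputs and the gauge as short disjoint segments, with the gauge ending on the top side. Call these segments *terminals*. Let $z_a$ be the inner endpoint of terminal $a$, and let $\sum_i\mu_{ai}t_i$ be the coefficient required on it.

For each $i\le N$, draw in the open square a polygonal tree $T_i$ with all degrees at most $3$. Its leaves are a new root point and those $z_a$ with $\mu_{ai}\ne0$. Arrange that the vertex preceding each such $z_a$ has degree $2$. Take the drawing in general position, so that edges at a vertex are pairwise nonparallel and all other intersections are transversal crossings of two edges.

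Next attach short segments, called *stubs*, in new directions and crossing nothing. Attach exactly $d$ stubs at each $z_a$. At every other vertex of a tree, attach enough stubs to make it rigid. Finally, make the free end of each stub rigid by joining it to the top side with $d+1$ segments in general position. Declare all crossings to be vertices.

Prescribe the coefficient $t_i$ on the root edge of $T_i$. This determines the coefficients on $T_i$ and on the stubs at its rigid vertices. At $z_a$, the terminal and the $d$ stubs give a basis, so (6.1) has a unique solution for their coefficients. Each stub then determines the coefficients of its $d+1$ final segments. All the equations are now satisfied, so the stresses are parametrized by $t\in\mathbb R^N$.

The coefficient of terminal $a$ is a linear combination of the coefficients of the tree edges arriving at $z_a$. Each occurs with a nonzero factor, because such an edge and the $d$ stubs are independent. By the adjustable-ratio property, we can choose the stub directions at the vertex of $T_i$ preceding $z_a$ so that this edge contributes exactly $\mu_{ai}t_i$. These choices do not affect one another. We make them before drawing the final segments. ∎

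**Proposition 6.2.** *For $k\ge2$ there is a bounded domain $\Omega\subset\mathbb R^2$ such that $Z$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$.*

*Proof. Step 1: the domain.* For each $j$, take two patterns from Lemma 6.1, both with $N=N_j$ and $\lambda=\lambda_j$. The first has $N'=N_{j-1}$ and is used in generation $m_j$. The second has $N'=N_j$ and is used in the other generations of stage $j$.

Mark two interior points on every edge $e$. At each marked point use orthonormal coordinates centred there, with $x_2=\ell_e$. Choose $R_j\le1$ so small that, in each of the two patterns, the squares $[-2R_j,2R_j]^2$ at the marked points are disjoint, lie in the open unit square, and meet the pattern only in the interior of their own edge.

Take $\gamma=2$ and a schedule satisfying (4.2) and $2^{-m_j}\le R_j/2$. Put
$$\phi(x,y)=(1+x/4,\ y/4),\qquad S_m=\phi^m([0,1]^2),\qquad U=\operatorname{int}\bigcup_{m\ge m_1}S_m.$$
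The domain $U$ is bounded and simply connected. Place the pattern of generation $m$ in $S_m$ by $\phi^m$. Each output then continues as the corresponding input of the next square. Let $\Gamma$ be the resulting graph, which is locally finite in $U$.

Assign to each marked point of generation $m$ the parameter
$$\eta=\begin{cases}2^{-m}&\text{if the point lies on the gauge and }m=m_j,\\4^{-m}&\text{otherwise.}\end{cases}$$
Remove $\Gamma$ from $U$. At each marked point, in the coordinates of the pattern, also remove $[-R_j,R_j]\times[-\eta,\eta]$. Then put back the channel $(-\rho,\rho)\times[-\eta,\eta]$, where $\rho=\eta^{2p-1}$.

Call the result $\Omega$. It is open. It is connected, since the channels join adjacent faces. Around each marked point it contains a copy of $\mathcal N(R_j,\eta,\eta^{2p-1})$.

For a function $u$ on $\Omega$, put $u_m=(4^d/\theta)^m\,u\circ\phi^m$. By the choice of $\theta$,
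$$\|\nabla^iu\|_{L_p(\phi^mY)}=(4^{i-d}/2)^m\,\|\nabla^iu_m\|_{L_p(Y)}.\tag{6.2}$$
The factor is $2^m$ for $i=k$, and at most $2^{-m}$ for $i<k$.

*Step 2: the embedding.* For $t\in Z$, give the edge $\phi^me$ the coefficient $\theta^mc_e(t)$. Then (6.1) holds at every vertex in $U$, including the junctions between squares.

Since $U$ is simply connected, there is a function $P$, polynomial of degree at most $d$ on each component of $U\setminus\Gamma$, whose jump across $\phi^me$ (left minus right) is $\theta^mc_e(t)\ell_{\phi^me}^d$. To define it, sum the jumps along a path; (6.1) makes the sum independent of the path. Normalize $P$ to vanish on the component that runs along the bottom side.

The rescaled function $P_m$ has jumps $c_e(t)\ell_e^d$ and vanishes on the bottom face. Its derivatives of order at most $d$ on the unit square are therefore bounded by $K_j\|t\|$.

Put $At=P$ outside the channels. In a channel across $e$, let $P_-$ be the polynomial of $P_m$ to the right of $e$, and put
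$$(At)_m=P_-+c_e(t)\,\chi(x_2/\eta)\,x_2^d.$$
Then $At$ is smooth on $\Omega$, and the derivatives of $(At)_m$ of order at most $d$ are still bounded by $K_j\|t\|$.

Its $k$th derivatives vanish outside the channels. In a channel they are at most $C|c_e(t)|/\eta$. The channel has area $4\eta^{2p}$, so their $L_p$ norm there is at most $C\eta|c_e(t)|$. By (6.2),
$$\|At\|_{W^{k,p}(\Omega\cap\operatorname{int}S_m)}\le K_j2^{-m}\|t\|+C|\lambda_j(t)|\,1_{\{m=m_j\}}.$$
By (4.2), $A$ is bounded.

*Step 3: the maps $B^m$.* Let $u\in W^{k,p}(\Omega)$, and let $m$ belong to stage $j$. Put
$$\mathcal E_m=2^{-m}\|\nabla^ku\|_{L_p(\Omega\cap S_m)}.$$
By (6.2), this is the norm of $\nabla^ku_m$ on the corresponding part of the unit square.

For each face $F$ of the pattern in the open unit square, let $F^\circ$ be $F$ minus the rectangles $[-R_j,R_j]\times[-R_j/2,R_j/2]$ at the marked points. This open set is connected, because a path can be rerouted around each rectangle inside its larger square. It does not depend on the schedule, it lies in $\phi^{-m}\Omega$, and it contains the adjacent end squares $D_\pm$ of the dumbbells.

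Fix a square $D_F\subset F^\circ$ and put $P_F=\Pi_{D_F}u_m$. For an edge $e$, let $J_e$ be the polynomial of its left face minus that of its right face. By (4.1) and Lemma 4.1(b), at each marked point $z$ of $e$,
$$|\partial^\alpha J_e(z)|\le K_j\mathcal E_m\quad(|\alpha|<d),\qquad|\partial^\alpha J_e(z)|\le(C\eta^{-1}+K_j)\mathcal E_m\quad(|\alpha|=d).\tag{6.3}$$

In the finite-dimensional space of all families $(P_F)$ of polynomials of degree at most $d$, let $\mathcal V$ be the subspace on which all the quantities in the first inequality of (6.3) vanish. For a family in $\mathcal V$, each $J_e$ is homogeneous of degree $d$ about both marked points. Subtracting the two Euler identities shows that $J_e$ is constant in the direction of $e$. Hence $J_e$ is a multiple of $\ell_e^d$.

The jumps around a vertex telescope, so these multiples form a stress. Thus $J_e=c_e(s)\ell_e^d$ for a unique $s\in\mathbb R^{N_j}$.

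Fix a linear projection onto $\mathcal V$, depending only on the pattern. Apply it to the family obtained from $u$, and let $B^mu$ be the resulting vector $s$. The projection changes the family by at most a constant times the largest of the functionals defining $\mathcal V$. Therefore
$$\|J_e-c_e(B^mu)\ell_e^d\|\le K_j\mathcal E_m\quad\text{for every }e.\tag{6.4}$$

*Step 4: the criterion.* If $u=At$, the family $(P_F)$ already lies in $\mathcal V$ and has jumps $c_e(t)\ell_e^d$. This gives (R1).

For (R2), let $F$ be the face above the $i$th output of generation $m$. Let $F'$ be the face above the $i$th input of generation $m+1$. The sets $F^\circ$ and $\phi(F'^\circ)$ are joined by a small disc centred on the common side of the two squares. The disc depends only on the two patterns. Applying (4.1) to $u_m$ gives
$$\|P_F-\theta4^{-d}P_{F'}\circ\phi^{-1}\|\le K_j(\mathcal E_m+\mathcal E_{m+1}).$$
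The same holds for the faces below these edges. Take the difference, apply $\partial_y^d$, and use (6.4) in both generations. We obtain
$$\theta\,|B_i^mu-B_i^{m+1}u|\le K_j(\mathcal E_m+\mathcal E_{m+1}),$$
which gives (R2).

For (R3), take $m=m_j$ and let $e$ be the gauge, so that $\eta=2^{-m}$. By (6.3) and (6.4),
$$|\lambda_j(B^mu)|\le(C2^m+K_j)\mathcal E_m\le C\|\nabla^ku\|_{L_p(\Omega\cap S_m)}+K_j2^{-m}\|u\|.$$
This is (R3) with $\Omega_j=\Omega\cap\operatorname{int}S_{m_j}$. Lemma 4.2 completes the proof. ∎

## 7. Proofs of Theorems C and A

**Proof of Theorem C.** We may assume $X\ne\{0\}$. Proposition 3.1, combined with Propositions 5.1 and 6.2, gives (a) for $n=3$ and gives (b).

For $n>3$, use $\Omega\times(0,1)^{n-3}$, which is again a topological ball. Averaging over the additional variables projects its Sobolev space, or its $BV$ space, onto the corresponding space of $\Omega$. ∎

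**Proof of Theorem A.** Statement 1 trivially implies 2.

Suppose 3 fails. Then $p\ne2$, and either $n\ge3$, or $n=2$ and $k\ge2$. Apply Theorem C to a subspace of $\ell_p$ without the AP, using Lemma 3.2 when $p=1$. The resulting Sobolev space fails the AP, so 2 fails. In the same way, for each $n\ge3$ there is a bounded domain whose $BV$ space fails the AP.

Suppose 3 holds. For $p=2$ the spaces are Hilbert spaces, and the case $(n,k)=(2,1)$ is Theorem B. For $n=1$, the space $W^{k,p}(\Omega)$ is the $\ell_p$-sum of the spaces $W^{k,p}(I)$ over the components $I$ of $\Omega$. These have the BAP with a uniform constant:

- If $|I|\ge1$, there is a uniformly bounded extension operator into $W^{k,p}(\mathbb R)$, and $(1+d/dx)^k$ is an isomorphism of that space onto $L_p(\mathbb R)$.
- If $|I|<1$, the Poincaré inequality shows that $u\mapsto\big(u^{(k)},(|I|^{1/p-1}\int_Iu^{(i)})_{i<k}\big)$ is a uniform isomorphism onto $L_p(I)\oplus\ell_p^k$.

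Thus 1 holds.

Finally, $BV(\Omega)$ has the BAP for $n=2$ by Theorem B. For $n=1$ it is complemented in $BV(\Omega\times(0,1))$, so it also has the BAP. ∎
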